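\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\avH}{\widetilde H_\infty}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
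\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\nmExt}{\mathsf{nmExt}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Dig}{\mathsf{Dig}}
\newcommand{\hash}{\mathsf{hash}}

\begin{document}

\title{Constantly Many Good Sources Suffice\\against Local Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $K$ out of $N$ sources are independent and have min-entropy $k$, and that each remaining source is an arbitrary function of $d$ of the good ones. How large must $K$ be for us to extract uniform bits? For $d=0$, Chattopadhyay and Goodman (2025) gave an explicit low-error extractor with $K=3$, and left positive $d$ open. In that setting, the explicit low-error construction of Chattopadhyay, Goodman, Goyal and Li (STOC '20) requires $K\geq N^{1-\gamma}$, for a small constant $\gamma$.

We show that $K=O(d^3)$ suffices for every constant $d$. Our extractor is explicit, has error $2^{-k^{\Omega(1)}}$, and works for $n$-bit sources with $k\geq\poly(N,\log n)$. For growing $d$, it follows that $K=O(dN^\delta)$ suffices for every constant $\delta>0$. The constant-locality extractor works even if the good sources are hidden and only local functions of them are observed.

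The main ingredient is a direct product theorem for non-malleable extractors with correlated seeds. We apply it on a large grid of samples, where the randomness of one good seed outgrows everything that the bad sources can leak.
\end{abstract}

\section{Introduction}

Cryptographic and distributed protocols are designed for uniform random bits, but physical devices produce bits that are biased and correlated. A \emph{randomness extractor} is a deterministic function that closes this gap.

\begin{definition}[Randomness extractor]
A function $\Ext$ with $m$ output bits is an \emph{extractor with error $\eps$} for a family $\mathcal X$ of distributions if, for each $\X\in\mathcal X$, the statistical distance between $\Ext(\X)$ and the uniform distribution $\U_m$ is at most $\eps$.
\end{definition}

We measure the randomness of a source by its min-entropy $H_\infty(\X)=-\log\max_x\Pr[\X=x]$. High min-entropy alone does not permit extraction, and the classical remedy is to assume several \emph{independent} sources \cite{CG88}. Three such sources of polylogarithmic min-entropy suffice for negligible error \cite{Li15}. However, one of our devices may have failed, or may be listening to its neighbors. This raises the question:
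\begin{center}
What if most of the sources are bad, and the bad ones depend on the good ones?
\end{center}

\subsubsection*{Adversarial sources}

Chattopadhyay, Goodman, Goyal and Li \cite{CGGL20} proposed the following model.

\begin{definition}[Adversarial source]
An \emph{$(N,K,n,k)$-adversarial source of locality $d$} is a sequence $\X=(\X_1,\dots,\X_N)$ of $n$-bit sources such that:
\begin{itemize}
\item at least $K$ of them, the \emph{good} sources, are independent and each have min-entropy at least $k$;
\item each remaining source is an arbitrary function of at most $d$ good sources.
\end{itemize}
\end{definition}

The extractor knows neither the positions of the good sources nor the pattern of dependence. The bad sources may also share any randomness that is independent of the good sources, since it can be fixed in the analysis. In cryptographic terms, $N$ parties wish to generate a common random string, and each corrupt party eavesdrops on $d$ honest ones before it speaks. Such applications call for negligible error.

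At least $d+1$ good sources are necessary once $N\geq2d$.\footnote{Consider the first output bit. If every value of the first $d$ sources has a completion with output $0$, let those sources be uniform and let the others supply the completion. Otherwise, some value of the first $d$ sources forces output $1$. Fix that value and let the other sources be uniform.} This obstruction does not grow with $N$, which leads to the question that we study.
\begin{center}
Can an explicit low-error extractor work with a number of good sources that depends only on $d$?
\end{center}

\subsubsection*{Prior constructions}

For $d=0$ the answer is yes. The number of good sources was reduced from about $\sqrt N$ \cite{CGGL20} to $N^{0.01}$ \cite{CG21}, and then to $3$ by Chattopadhyay and Goodman \cite{CG25}, who point to positive locality as a remaining direction.

For positive locality, the explicit low-error extractor of \cite{CGGL20} needs $K\geq N^{1-\gamma}$ and tolerates $d\leq K^\gamma$, for a small constant $\gamma>0$. It is designed for the regime in which $k$ is at least polynomial in the number of sources. That paper reaches $K\geq N^\delta$ for all $\delta>0$ only non-explicitly.

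Extractors for other models give partial results when $d\leq2$. A source of locality $1$ is a sumset source, so $K=2$ suffices for polynomially small error \cite{CL22}. It also suffices for negligible error when the entropy rate $k/(Nn)$ is constant \cite{Li26}. For locality $2$, the recent extractors for quadratic sources \cite{CGZ26} give polynomially small error with $K=\operatorname{polylog}(Nn)$. For $d\geq2$, we know of no earlier explicit low-error extractor with $K$ independent of $N$, even if the good sources are perfectly uniform.

\subsection{Our results}

\subsubsection*{Extractors for adversarial sources}

We answer the question for every constant $d$, in the regime of \cite{CGGL20} where the entropy is polynomial in the number of sources.

\begin{theorem}[Constant locality]\label{thm:main}
For every $d\geq1$ there are constants $C,\gamma>0$ with the following property. For all $k\geq(N\log n)^C$, there is an explicit extractor $\Ext:(\zo^n)^N\to\zo^m$ for $(N,K,n,k)$-adversarial sources of locality $d$ with $K=8d^3$ good sources. Its output length is $m=\lceil k^\gamma\rceil$ and its error is $2^{-m}$.
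\end{theorem}

In particular, polylogarithmic min-entropy suffices for any polylogarithmic number of sources. A sampling argument then handles unbounded locality, replacing the exponent $1-\gamma$ of \cite{CGGL20} by an arbitrarily small one.

\begin{theorem}[Unbounded locality]\label{thm:large}
For every $\delta>0$ there are constants $C,\gamma>0$ with the following property. For all $k\geq(N\log n)^C$, there is an explicit function with output length $m=\lceil k^\gamma\rceil$ that extracts, with error $2^{-m}$, from every $(N,K,n,k)$-adversarial source of locality $d\geq1$ with $K\geq CdN^\delta$.
\end{theorem}

Two gaps remain. We do not reach $K=d+1$. Also, our entropy requirement grows polynomially with $N$, whereas that of \cite{CG25} for $d=0$ does not depend on $N$.

\subsubsection*{Leakage-resilient extractors for network sources}

Theorem~\ref{thm:main} is a special case of a result in which the independent sources need not appear in the input at all.

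\begin{definition}[Network source]
Let $\Z=(\Z_v)_{v\in V}$ be independent \emph{hidden variables}. A source $\X=(\X_1,\dots,\X_N)$ is a \emph{$(d,K,k)$-network source} if:
\begin{itemize}
\item each \emph{block} $\X_i$ is a function of at most $d$ hidden variables;
\item no function of fewer than $K$ hidden variables guesses $\X$ with probability greater than $2^{-k}$.
\end{itemize}
\end{definition}

We also allow leakage by the bounded collusion protocols of \cite{KMS19}. In a \emph{$d$-local protocol}, each bit of the transcript is a function of the earlier bits and of $d$ hidden variables, which may be chosen using those bits.

\begin{theorem}[Network sources]\label{thm:network}
For every $d\geq1$ there are constants $C,\gamma>0$ with the following property. For all $k\geq(N\log n)^C$ and $m=\lceil k^\gamma\rceil$, there is an explicit $\Ext:(\zo^n)^N\to\zo^m$ such that
\[
(\Ext(\X),\Pi(\Z))\approx_{2^{-m}}(\U_m,\Pi(\Z))
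\]
for every $(d,8d^3,k)$-network source $\X$ and every $d$-local protocol $\Pi$ with $m$ bits of communication.
\end{theorem}

To see the difficulty, recall that the extractor of \cite{CG25} takes the XOR of one call per triple of sources. Every call except the good one misses a good source, and so can be treated as number-on-forehead leakage. With positive locality, other calls can see all of the good sources, grouped in incompatible ways. Such calls can really cancel. For example, if $z_1,\dots,z_4\in\F_{2^n}^2$ and $x_{uv}=\det(z_u,z_v)$, then
\[
x_{12}x_{34}+x_{13}x_{24}+x_{14}x_{23}=0.
\]

We prevent this by making the calls asymmetric. Each call applies a non-malleable extractor to one tuple of blocks, seeded by a very short \emph{digest} of another tuple. We analyze a call whose tuples depend on as many hidden variables as possible, even if they consist entirely of bad sources. Say that they depend on disjoint sets $V_1$ and $V_2$, each of size $s$. The harmful digests are those that link $V_1$ to $V_2$. We cannot afford to condition on them, because together they are much longer than our own seed.

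We therefore use H\"older's inequality to pass to a grid with $M$ samples of each variable in $V_2$. By maximality, each harmful digest misses a variable of $V_2$, so it is described on the grid by $M^{s-1}$ values. Our digest takes $M^s$ nearly independent values. For large $M$ the conditioning becomes affordable, provided that the error shrinks exponentially in the number of seeds. Our direct product theorem (Lemma~\ref{lem:product}) supplies exactly this.

Several ingredients come from earlier work. Taking the XOR over tuples follows \cite{CGGL20,CG25}. The observation that non-malleability implies number-on-forehead hardness, which we use for the digests, is due to \cite{CG25}. Our non-malleable extractor follows the advice paradigm of \cite{CGL16}. Comparing the size of a grid with the size of its faces is familiar from lower bounds for simultaneous messages \cite{BGKL03}, and our use of the chain rule is in the style of \cite{Raz98}.

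\subsubsection*{Organization}

Section~\ref{sec:prelims} collects the tools that we import. Section~\ref{sec:reduction} reduces network sources to a more rigid class, which we call regular sources. Section~\ref{sec:product} proves the direct product theorem, and Section~\ref{sec:regular} uses it to handle regular sources. Section~\ref{sec:together} derives the three theorems above.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation}
Logarithms are base $2$, and $N,n\geq2$. Random variables are bold and have finite support. We write $x_T$ for the entries of $x$ indexed by a set or tuple $T$, and $x_{\leq m}$ for the first $m$ bits of $x$. The product $x\cdot y$ of two $r$-bit strings is taken in $\F_{2^r}$. We let $\chi_\xi(x)=(-1)^{\langle\xi,x\rangle}$. Inputs that are too short are padded with zeros. \emph{Explicit} means computable in deterministic polynomial time.

\subsection{Probability}

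We write $\A\approx_\eps\B$ when the statistical distance is at most $\eps$. We say that $\A$ is \emph{$\eps$-uniform given $\bH$} if $(\A,\bH)\approx_\eps(\U,\bH)$, where $\U$ is uniform and independent of $\bH$.

The average min-entropy is $\avH(\A\mid\bH)=-\log\E_{h\sim\bH}\max_a\Pr[\A=a\mid\bH=h]$. Conditioning on $c$ further bits lowers it by at most $c$. Moreover, $H_\infty(\A\mid\bH=h)\geq\avH(\A\mid\bH)-\log(1/\eps)$ except with probability $\eps$ over $h$ \cite{DORS08}. If two variables are independent given $\bH$, they remain so when we append to $\bH$ a function of $\bH$ and one of them.

We also use Shannon entropy $H$, relative entropy $\KL$, and their chain rules. By data processing, every event $\mathcal E$ satisfies
\begin{equation}\label{eq:kl}
\KL(\mu\|\pi)\geq\mu(\mathcal E)\log(1/\pi(\mathcal E))-1.
\end{equation}

\subsection{Extractors and correlation breakers}

A function $\Ext$ is a \emph{strong $(k,\eps)$-extractor} if $\Ext(\X,\bS)$ is $\eps$-uniform given $\bS$ whenever $H_\infty(\X)\geq k$ and $\bS$ is an independent uniform seed. We import three constructions, stated with weaker parameters than are known. In each, $C$ is a universal constant.

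\begin{theorem}[Seeded extractors \cite{GUV09}]\label{thm:guv}
For all $n,r,\eps$ and $q\geq C\log(n/\eps)$, there is an explicit strong $(C(r+q),\eps)$-extractor $\zo^n\times\zo^q\to\zo^r$.
\end{theorem}

\begin{theorem}[Three-source extractors \cite{Li15}]\label{thm:li}
For all $n,r,\lambda$, there is an explicit $\mathsf{3Ext}:(\zo^n)^3\to\zo^r$ that extracts with error $2^{-\lambda}$ from three independent sources of min-entropy at least $(2r\lambda\log n)^C$.
\end{theorem}

\begin{theorem}[Correlation breakers with advice \cite{CGL16,Coh16,Coh17}]\label{thm:cb}
For all $n,t,a,r,\lambda$ and $\sigma=\lceil2tar\lambda\log n\rceil^C$, there is an explicit $\CB:\zo^n\times\zo^\sigma\times\zo^a\to\zo^r$ with the following property. Let $(\X^0,\dots,\X^t)$ be independent of $(\bS^0,\dots,\bS^t)$, where $H_\infty(\X^0)\geq\sigma$ and $\bS^0$ is uniform. Let $\alpha^0\notin\{\alpha^1,\dots,\alpha^t\}$. Then $\CB(\X^0,\bS^0,\alpha^0)$ is $2^{-\lambda}$-uniform given $(\CB(\X^h,\bS^h,\alpha^h))_{h\in[t]}$ and $\bS^0,\dots,\bS^t$.
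\end{theorem}

It is standard that a strong extractor passes independence from its seed to its output.

\begin{fact}[Preserving independence]\label{fact:preserve}
Let $\Ext$ be a strong $(k,\eps)$-extractor with $r$ output bits. Let $\A$ determine $\A^0,\dots,\A^t$, let $\B$ determine $\B^0,\dots,\B^t$, and let $\A,\B$ be independent given $\bH$. Suppose that $\avH(\A^0\mid\bH)\geq k+tr+\log(1/\eps)$ and that $\B^0$ is $\delta$-uniform given $\bH,\B^1,\dots,\B^t$. Then $\Ext(\A^0,\B^0)$ is $(\delta+2\eps)$-uniform given $\bH$, $\B$ and $(\Ext(\A^h,\B^h))_{h\in[t]}$.
\end{fact}

\begin{proof}
Fix $\bH,\B^1,\dots,\B^t$. Then fix the $t$ other outputs, which are now functions of $\A$. The two sides remain independent, $\B^0$ has average distance at most $\delta$ from uniform, and $\A^0$ has min-entropy at least $k$ except with probability $\eps$. Now apply the extractor guarantee.
\end{proof}

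\subsection{Communication complexity}

A \emph{cylinder product} in variables $(z_v)_{v\in V}$ is a function $\psi=\prod_{v\in V}\psi_v$, where $\psi_v$ takes values in $[-1,1]$ and does not depend on $z_v$. Any product of $[-1,1]$-valued functions that each miss some variable has this form. The case $M=2$ of the next fact is the usual tool for number-on-forehead lower bounds \cite{BNS92}.

\begin{fact}[Grid inequality]\label{fact:grid}
Let $\Y=(\Y_1,\dots,\Y_s)$ have independent coordinates, and let $M$ be even. Take $M$ independent copies $\Y_v^1,\dots,\Y_v^M$ of each coordinate. For $j\in[M]^s$, put $\Y^j=(\Y_1^{j_1},\dots,\Y_s^{j_s})$. Then every real function $f$ and cylinder product $\psi$ satisfy
\[
|\E[f(\Y)\psi(\Y)]|^{M^s}\leq\E\prod_{j\in[M]^s}f(\Y^j).
\]
\end{fact}

\begin{proof}
Since $\psi_1$ does not depend on the first variable, Jensen's inequality gives
\[
|\E[f\psi]|^M\leq\E_{\Y_2,\dots,\Y_s}\Big(\E_{\Y_1}f\prod_{v\geq2}\psi_v\Big)^M
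=\E\prod_{i=1}^M\Big(f\prod_{v\geq2}\psi_v\Big)(\Y_1^i,\Y_2,\dots,\Y_s).
\]
Raise this to the power $M^{s-1}$, move the expectation over $\Y_1^1,\dots,\Y_1^M$ outside by Jensen's inequality, and induct on $s$.
\end{proof}

\section{A reduction from network sources to regular sources}\label{sec:reduction}

A block may depend strongly on some hidden variables and weakly on others, and this may change from one outcome to the next. We reduce to sources in which many blocks depend strongly on the largest permitted number of variables.

\begin{definition}[Regular source]
A function of independent variables $(\Z_v)_{v\in E}$ is \emph{$\theta$-live} if, for each $v\in E$ and each fixing of the other variables, it has min-entropy at least $\theta$.

A source $\X=(\X_1,\dots,\X_N)$ with hidden variables $(\Z_v)_{v\in V}$ is \emph{$(w,a,\theta)$-regular} if $|V|=2wa$ and:
\begin{itemize}
\item each block $\X_i$ is a function of $\Z_{E_i}$, for a set $E_i\subseteq V$ of size at most $a$, called its \emph{support};
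\item there are $2w$ blocks that are $\theta$-live and whose supports partition $V$.
\end{itemize}
\end{definition}

We need a leakage-resilient extractor for regular sources that also has a special form.

\begin{definition}[Hard and simple functions]
A function $f:(\zo^n)^N\to\zo^m$ is \emph{hard} on a source $\X$ with hidden variables $\Z$ if
\[
|\E[\chi_\xi(f(\X))\psi(\Z)]|\leq2^{-m}
\]
for all $\xi\neq0$ and all cylinder products $\psi$. It is \emph{$(w,\ell)$-simple} if
\[
f(x)=\bigoplus_{T,T'\in[N]^w}G_{T,T'}\big(x_T,\Dig(x_{T'})\big)
\]
for some functions $G_{T,T'}$ and some $\Dig:(\zo^n)^w\to\zo^\ell$. We call the summands \emph{calls} and the strings $\Dig(x_{T'})$ \emph{digests}.
\end{definition}

The reduction uses one such function for each possible value of $a$. As $a$ grows, the calls involve more blocks but have shorter digests. Each function can therefore treat all the others as leakage.

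\begin{lemma}[Regular sources $\implies$ network sources]\label{lem:reduction}
Let $d,m\geq1$ and $w_a=d+a+2$. For each $a\in[d]$, let $f_a:(\zo^n)^N\to\zo^{m_a}$ be $(w_a,\ell_a)$-simple and hard on all $(w_a,a,\theta_a)$-regular sources. Suppose that $d+2\leq\theta_a\leq n-1$ and
\begin{equation}\label{eq:params}
m_a\geq3m+d+N+\sum_{c>a}\big(2N\theta_c+N^{w_c}\ell_c\big),\qquad k\geq3m+1+2N\sum_{c=1}^d\theta_c.
\end{equation}
Put $\Ext(x)=\bigoplus_{a\in[d]}f_a(x)_{\leq m}$. Then $\Ext(\X)$ is $2^{-m}$-uniform given $\Pi(\Z)$, for every $(d,8d^3,k)$-network source $\X$ and every $d$-local protocol $\Pi$ with $m$ bits of communication.
\end{lemma}

\begin{proof}
The indicator $\psi$ of any transcript is a product of $\zo$-valued functions of at most $d$ variables each. We will show, for every $\xi\neq0$, that
\begin{equation}\label{eq:goal}
|\E[\chi_\xi(\Ext(\X))\psi(\Z)]|\leq2^{-3m}.
\end{equation}
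By Fourier inversion, the probability of each of the $2^{2m}$ pairs of an output and a transcript is then within $2^{-3m}$ of its ideal value. This implies the lemma.

\paragraph{Phase I: Partitioning the outcomes.}
We run the following process on an outcome $z$ of $\Z$. It maintains a set $F$ of \emph{frozen} variables, initially empty. For each block $i$, it also maintains a set $E_i$ and a function $g_i$ of the variables in $E_i$, whose value at $z$ is the value of the block. Initially these are the set and function that define $\X_i$.

The rounds are $a=d,d-1,\dots,1$. At the start of round $a$, we will have $|E_i\setminus F|\leq a$ for all $i$. Call block $i$ \emph{wide} if equality holds. Call a wide block \emph{active at $z$} if, for every $v\in E_i\setminus F$, resampling $z_v$ leaves $g_i(z)$ unchanged with probability at most $2^{-\theta_a-1}$.

In round $a$, greedily choose, in index order, a maximal family of active blocks whose sets $E_i\setminus F$ are pairwise disjoint. If it has at least $2w_a$ members, record which blocks are active and stop. Otherwise, record which blocks are active and do the following.
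\begin{enumerate}
\item For each wide block $i$ that is not active, take the first $v\in E_i\setminus F$ that witnesses this. Given $z_{E_i\setminus\{v\}}$, list in lexicographic order the values of $g_i$ that have probability greater than $2^{-\theta_a-1}$. The value $g_i(z)$ appears in this list, at some position $\iota\leq2^{\theta_a+1}$. Record $(v,\iota)$ and delete $v$ from $E_i$. Replace $g_i$ by the function that outputs entry $\iota$ of the list, or $0^n$ if there is no such entry.
\item Add to $F$ the sets $E_i\setminus F$ of all blocks in the chosen family.
\end{enumerate}
By maximality, step 2 freezes a new variable of every active block. So every wide block loses an unfrozen variable, and the invariant holds for $a-1$.

A \emph{cell} is the set of outcomes that produce a given record. The record determines $F$ and all the $E_i$ and $g_i$. Given the earlier rounds of the record, the entry for block $i$ depends only on the original variables of that block. Hence the indicator of a cell is a product of $\zo$-valued functions of at most $d$ variables each. In a round $c$ that does not stop, each block has at most $2+d2^{\theta_c+1}\leq2^{2\theta_c}$ possible entries.

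Consider a cell on which the process never stops. On this cell, $\X$ agrees with a function of $\Z_F$, and
\[
|F|\leq\sum_{a=1}^d(2w_a-1)a=\frac{d(d+1)(10d+11)}6\leq7d^3.
\]
So the cell has probability at most $2^{-k}$. By \eqref{eq:params}, all such cells together have probability at most $2^{-3m-1}$.

\paragraph{Phase II: Finding a regular source.}
At most $2^{N+2N\sum_{c>a}\theta_c}$ cells stop in round $a$. Fix one of them. Select $2w_a$ blocks from its final family, and let $V^*$ be the union of their sets $E_i\setminus F$. Fix all variables outside $V^*$ arbitrarily. Now every $g_i$ depends on at most $a$ of the $2w_aa$ remaining variables.

The selected blocks are active throughout the cell, but we need them to be live everywhere. To arrange this, attach an independent uniform string $\rho_v\in\zo^n$ to each variable $v\in V^*$. At every point where a selected block $i$ is not active, redefine $g_i$ to be $\bigoplus_{v\in E_i\setminus F}\rho_v$. This changes nothing on the cell.

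Fix all but one of the variables of a selected block. Any given value now receives probability at most $2^{-\theta_a-1}$ from the active points, and at most $2^{-n}\leq2^{-\theta_a-1}$ from the other points. Thus the selected blocks are $\theta_a$-live. The functions $g_i$ therefore define a $(w_a,a,\theta_a)$-regular source $\X'$ that equals $\X$ on the cell.

\paragraph{Phase III: Treating the other functions as leakage.}
If $c<a$, each call of $f_c(\X')$ depends on at most $2w_ca<|V^*|$ variables.

If $c>a$, then $w_c\leq2d+2<2w_a$, so each $w_c$-tuple of blocks depends on fewer than $|V^*|$ variables. Split the cell according to the values of all digests of $f_c(\X')$, for all $c>a$. The indicator that a given digest takes a given value misses a variable. So does each call of $f_c$, once its digest is replaced by that value.

Since $d<|V^*|$, both $\psi$ and the indicator of the cell are cylinder products too. The contribution of each piece to \eqref{eq:goal} is therefore the correlation of a nontrivial character of $f_a(\X')$ with a cylinder product. This is at most $2^{-m_a}$, for every fixing of the variables outside $V^*$. By \eqref{eq:params}, all pieces of all cells that stop in round $a$ contribute at most $2^{-3m-d}$ together. The total is at most $d2^{-3m-d}+2^{-3m-1}\leq2^{-3m}$.
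\end{proof}

\section{A direct product theorem for non-malleable extractors}\label{sec:product}

We use a seeded non-malleable extractor whose seed comes with a \emph{label}. Its output must be independent of any call made with a different source value or a different label.

\begin{definition}[Labelled NME]
A function $\nmExt:\zo^n\times\zo^n\times\zo^\sigma\to\zo^r$ is a \emph{$(t,\kappa,\lambda)$-NME} if the following holds. Let $\X=(\X^h)_{h=0}^t$ be independent of $\Y=(\Y^h,\bS^h)_{h=0}^t$, where $H_\infty(\X^0)\geq\kappa$ and $\bS^0$ is uniform. Put
\[
\nu=\Pr\big[(\X^h,\Y^h)=(\X^0,\Y^0)\text{ for some }h\in[t]\big].
\]
Then $\nmExt(\X^0,\Y^0,\bS^0)$ is $(2^{-\lambda}+\nu)$-uniform given $\Y$ and $(\nmExt(\X^h,\Y^h,\bS^h))_{h\in[t]}$.
\end{definition}

Such an object can be built by standard methods. We include the proof because we need the output to be longer than the seed.

\begin{lemma}[Explicit labelled NMEs]\label{lem:nme}
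For all $n,t,\lambda$ there is a seed length $\sigma$, with $\lambda\leq\sigma\leq\poly(t,\lambda,\log n)$, such that for every output length $r$ there is an explicit $(t,\kappa,\lambda)$-NME with $\kappa=r\cdot\poly(t,\lambda,\log n)$.
\end{lemma}

\begin{proof}
Let $C$ be a large constant. Put $\eps=2^{-\lambda-4}$, $q=C\lceil\log(tn/\eps)\rceil$ and $\Delta=4q(t+1)$. Let $\CB$ come from Theorem~\ref{thm:cb}, with $4q$ advice bits, $q$ output bits and error $\eps^22^{-\Delta}$. Let $\sigma_2$ be its seed length, and put
\[
\sigma_3=C(\Delta+t\sigma_2),\qquad\sigma=q+\sigma_2+\sigma_3,\qquad\kappa=Ctr\sigma.
\]
We may assume $\kappa\leq n$, since the claim is otherwise vacuous. Let $\Ext_q$ and $\Ext_r$ be the extractors of Theorem~\ref{thm:guv} with $q$-bit seeds, error $\eps$, and $q$ and $r$ output bits. Let $\hash_u(x)$ be the value at $u\in\F_{2^q}$ of the polynomial whose coefficients are the bits of $x$. Two distinct strings collide for at most an $n2^{-q}\leq\eps/t$ fraction of the points $u$.

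On input $(x,y,s)$, split $s$ into $s_1,s_2,s_3$, of lengths $q,\sigma_2,\sigma_3$. Compute
\[
u=\Ext_q(x,s_1),\qquad\alpha=(s_1,u,\hash_{s_1}(x),\hash_u(y)),\qquad o=\CB(x,s_2,\alpha),
\]
and output $\Ext_r(x,\Ext_q(s_3,o))$. In the analysis, a superscript $h$ marks the values in call $h$.

If $\alpha^h=\alpha^0$, then $\X^h$ and $\X^0$ collide under the hash key $s_1^0$, and $\Y^h$ and $\Y^0$ collide under the key $u^0$. The first key is uniform given $\X$, and the second is $\eps$-uniform given $\Y$. So $\alpha^0$ differs from all other advice strings, except with probability $\nu+3\eps$.

Let $\bH_1$ consist of all the advice strings, which have $\Delta$ bits in total. They can be revealed in three messages, from the $\Y$ side, then the $\X$ side, then the $\Y$ side. So $\X$ and $\Y$ are independent given $\bH_1$. Except with probability $2\eps$, fixing $\bH_1$ costs each of $\X^0$ and $\bS_2^0$ at most $\Delta+\log(1/\eps)$ bits of min-entropy.

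Fix a value of $\bH_1$ that avoids these failures. Let $\bO^h$ be the output of $\CB$ in call $h$. For a value $s$ of $s_2^0$, let $e(s)$ be the distance of $\bO^0$ from uniform given $\bO^1,\dots,\bO^t$, maximized over all fixed values of $s_2^1,\dots,s_2^t$. Theorem~\ref{thm:cb}, with the maximizers as the other seeds, gives $\E[e(\U)]\leq\eps^22^{-\Delta}$. Hence $\E[e(\bS_2^0)]\leq\eps$. Overall, $\bO^0$ is $(\nu+6\eps)$-uniform given $\bO^1,\dots,\bO^t$ and $\bH_2=(\bH_1,\bS_2^0,\dots,\bS_2^t)$.

Given $\bH_2$, the $\bO^h$ are functions of $\X$. Put $\bP^h=\Ext_q(\bS_3^h,\bO^h)$. By Fact~\ref{fact:preserve}, $\bP^0$ is $(\nu+8\eps)$-uniform given $\bP^1,\dots,\bP^t$ and $\bH_3=(\bH_2,\bO^0,\dots,\bO^t)$. Given $\bH_3$, the $\bP^h$ are functions of $\Y$. A second application of Fact~\ref{fact:preserve} proves the claim with error $\nu+10\eps$. Both applications have enough entropy, since $\bH_3$ has only $\Delta+(t+1)(\sigma_2+q)$ bits.
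\end{proof}

We now run this experiment $p$ times on the same source, and ask for a failure probability that is exponentially small in $p$. The difficulty is that $p$ will be far larger than the seed length. We therefore cannot treat the other runs as additional tampered calls. Nor are the runs independent of each other.

\paragraph{Setup.}
Let $g,p,t\geq1$. Let $\nmExt$ be a $(t,\kappa,\lambda)$-NME with
\begin{equation}\label{eq:setup}
\lambda=500(t+1)g,\qquad\sigma\geq\lambda,\qquad r=8(t+1)\sigma,
\end{equation}
and put $\theta_0=2\kappa+4p(t+1)r$. Fix labels $y^0,\dots,y^t$. Let $\X=(\X^h)_{h=0}^t$ satisfy
\[
H_\infty(\X^0)\geq\theta_0,\qquad\Pr\big[(\X^h,y^h)=(\X^0,y^0)\text{ for some }h\in[t]\big]\leq2^{-\theta_0}.
\]
Let $\bS=(\bS_1,\dots,\bS_p)$ be independent of $\X$, where $\bS_j=(\bS_j^h)_{h=0}^t$. Assume that each $\bS_j^0$ is uniform given $(\bS_{j'})_{j'\neq j}$. Define
\[
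\A_j=\nmExt(\X^0,y^0,\bS_j^0),\qquad\B_j=\big(\nmExt(\X^h,y^h,\bS_j^h)\big)_{h\in[t]},
\]
and let $\A=(\A_j)_{j\in[p]}$ and $\B=(\B_j)_{j\in[p]}$.

\begin{lemma}[Direct product theorem]\label{lem:product}
In this setup, let $\mathcal L$ assign to each value of $(\bS,\B)$ a list of at most $2^{pr/2}$ strings. Then $\Pr[\A\in\mathcal L(\bS,\B)]\leq2^{-pg}$.
\end{lemma}

\begin{proof}
Let $\W_j=(\bS_j,\A_j,\B_j)$, and let $\pi$ be the law of $\W=(\W_j)_{j\in[p]}$. For $I\subseteq[p]$, fixing $\W_I$ amounts to fixing $\bS_I$ and conditioning $\X$ on an event. Call the value of $\W_I$ \emph{rare} if that event has probability less than $2^{-\theta_0/2}$. The probability that $\W_I$ is rare for some $I$ is at most
\[
2^p\cdot2^{p(t+1)r}\cdot2^{-\theta_0/2}\leq2^{-pg-1}.
\]

Fix a value of $\W_I$ that is not rare, and let $j\notin I$. Then $\X$ is still independent of $\bS_j$, and $\bS_j^0$ is still uniform. Also $\X^0$ has min-entropy at least $\theta_0/2\geq\kappa$, and $\nu\leq2^{-\theta_0/2}\leq2^{-\lambda}$. So $\A_j$ is $2^{1-\lambda}$-uniform given $(\bS_j,\B_j)$.

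Say that $j$ is \emph{heavy over $I$} at an outcome if $\pi(\A_j\mid\bS_j,\B_j,\W_I)>2^{1-r}$ there. Replacing $\A_j$ by a uniform string at least halves the probability of this event. Hence, for every value of $\W_I$ that is not rare,
\begin{equation}\label{eq:heavy}
\pi(j\text{ is heavy over }I\mid\W_I)\leq2^{2-\lambda}.
\end{equation}

Suppose that the lemma fails. Let $\mu$ be $\pi$ conditioned on the event that $\A\in\mathcal L(\bS,\B)$ and no $\W_I$ is rare. Then
\begin{equation}\label{eq:upper}
\KL(\mu\|\pi)\leq pg+1\leq2pg,\qquad H_\mu(\A\mid\bS,\B)\leq pr/2.
\end{equation}
For $j\notin I$, define
\[
\delta(j\mid I)=\E_{\W_I\sim\mu}\KL\big(\mu(\W_j\mid\W_I)\,\big\|\,\pi(\W_j\mid\W_I)\big).
\]
For any ordering $j_1,\dots,j_p$ of $[p]$, the chain rule gives $\sum_i\delta(j_i\mid\{j_1,\dots,j_{i-1}\})=\KL(\mu\|\pi)$. Put $\eta=1/(20(t+1))$, average over all orderings, and keep only the last $\lceil\eta p\rceil$ terms. We obtain a set $J$ with $|J|\geq(1-\eta)p$ and
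\[
\bar\delta:=\frac1{|J|}\sum_{j\in J}\delta(j\mid J\setminus\{j\})\leq\frac{2g}\eta=40(t+1)g.
\]
In particular, $\bar\delta+1\leq(\lambda-2)/10\leq r/10$.

Let $j\in J$ and $I=J\setminus\{j\}$. Apply \eqref{eq:kl} and \eqref{eq:heavy} for each value of $\W_I$. Under $\mu$, the probability that $j$ is heavy over $I$ is then at most $(\delta(j\mid I)+1)/(\lambda-2)$. By the chain rule, the conditional relative entropy of $\A_j$ given $(\bS_j,\B_j,\W_I)$ is at most $\delta(j\mid I)$. Therefore
\begin{align*}
H_\mu(\A_j\mid\bS_j,\B_j,\W_I)&\geq\E_\mu\log\frac1{\pi(\A_j\mid\bS_j,\B_j,\W_I)}-\delta(j\mid I)\\
&\geq(r-1)\Big(1-\frac{\delta(j\mid I)+1}{\lambda-2}\Big)-\delta(j\mid I).
\end{align*}
The average of the last expression over $j\in J$ is at least $0.9(r-1)-\bar\delta\geq0.8r$. Since conditioning cannot increase entropy,
\[
H_\mu(\A_J\mid\bS_J,\B_J)\geq\sum_{j\in J}H_\mu(\A_j\mid\A_{J\setminus\{j\}},\bS_J,\B_J)\geq0.8r|J|\geq0.76pr.
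\]
The parts of $\bS$ and $\B$ outside $J$ have at most $\eta p(t+1)(\sigma+r)\leq0.1pr$ bits. So $H_\mu(\A\mid\bS,\B)\geq0.66pr$, which contradicts \eqref{eq:upper}.
\end{proof}

An inner product turns this unpredictability into small bias.

\begin{corollary}[XOR version]\label{cor:xor}
In the same setup, let $\D$ be independent of $\X$. Suppose that $\D$ determines $\bS$ and a uniformly distributed string $\R\in\zo^{pr}$. Then, for all functions $\phi,\phi'$ with values in $[-1,1]$,
\[
\E_{\D}\Big|\E_{\X}\big[\phi(\X)\,\phi'(\D,\B)\,(-1)^{\langle\R,\A\rangle}\big]\Big|\leq2^{1-pg}.
\]
\end{corollary}

\begin{proof}
Let $\mathcal L(s,b)$ be the set of $a$ with $\Pr[\A=a\mid\bS=s,\B=b]>2^{-pr/2}$. By Lemma~\ref{lem:product}, outcomes with $\A\in\mathcal L(\bS,\B)$ contribute at most $2^{-pg}$. The other outcomes contribute at most $\E[\Gamma_{\bS}(\R)]$, where
\[
\Gamma_s(\rho)=\sum_b\Big|\sum_{a\notin\mathcal L(s,b)}c_{s,a,b}(-1)^{\langle\rho,a\rangle}\Big|,\qquad
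c_{s,a,b}=\E[\phi(\X)\mathbf 1_{\A=a,\B=b}\mid\bS=s].
\]
We have $\sum_{a\notin\mathcal L(s,b)}c_{s,a,b}^2\leq2^{-pr/2}\Pr[\B=b\mid\bS=s]^2$. Cauchy--Schwarz and Parseval then give $\E[\Gamma_s(\U_{pr})]\leq2^{-pr/4}$ for every $s$. Finally, $\Pr[\bS=s,\R=\rho]\leq2^{-pr}$, so
\[
\E[\Gamma_{\bS}(\R)]\leq\sum_s\E[\Gamma_s(\U_{pr})]\leq2^{p(t+1)\sigma-pr/4}=2^{-pr/8}\leq2^{-pg}.\qedhere
\]
\end{proof}

\section{An explicit construction for regular sources}\label{sec:regular}

We now build the functions required by Lemma~\ref{lem:reduction}. In this section, polynomial bounds may depend on the constants $w$ and $a$.

\begin{lemma}[Explicit hard functions]\label{lem:core}
Fix $w\geq4$ and $a\geq1$. For all $m$ and $N\leq n$, there are $\ell,\theta\leq\poly(N,m,\log n)$ and an explicit $(w,\ell)$-simple function $f:(\zo^n)^N\to\zo^m$ that is hard on all $(w,a,\theta)$-regular sources.
\end{lemma}

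We start with the digest. It is important that its correlation with cylinder products can be made much smaller than $2^{-\ell}$.

\begin{lemma}[Explicit digests]\label{lem:digest}
Fix $w\geq4$ and $a\geq1$. For all $n,\ell,\beta$, there are $\theta_1\leq\poly(\ell,\beta,\log n)$ and an explicit $\Dig:(\zo^n)^w\to\zo^\ell$ with the following property. Let $\X_1,\dots,\X_w$ be $\theta_1$-live functions whose supports have size $a$ and partition the hidden variables $\Z$. Then, for every $\zeta\neq0$ and every cylinder product $\psi$,
\[
|\E[\chi_\zeta(\Dig(\X_1,\dots,\X_w))\psi(\Z)]|\leq2^{-\beta}.
\]
\end{lemma}

\begin{proof}
Put $s=wa$ and $\lambda=2^s\beta+3$. Take a $(2^s-1,\kappa,\lambda)$-NME from Lemma~\ref{lem:nme}, with $wn$-bit inputs and $\ell$ output bits. Let $\mathsf{3Ext}$ come from Theorem~\ref{thm:li}, with error $2^{-\lambda}$ and output length equal to the seed length of this NME. Choose $\theta_1\geq\max(\kappa,\lambda+s)$ large enough for $\mathsf{3Ext}$, and define
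\[
\Dig(x_1,\dots,x_w)=\nmExt\big((x_4,\dots,x_w),\ (x_1,x_2,x_3),\ \mathsf{3Ext}(x_1,x_2,x_3)\big).
\]

Take two independent copies of each hidden variable, and evaluate $\Dig$ at the $2^s$ resulting points $\Z^\omega$, for $\omega\in\zo^s$. The sources of these calls are jointly independent of their labels and seeds, because the supports are disjoint.

Suppose $\omega\neq0$. Choose $v$ with $\omega_v=1$, and let block $i$ contain $v$ in its support. Fix everything except $\Z_v^0$. Then block $i$ is constant at $\Z^\omega$, and has min-entropy at least $\theta_1$ at $\Z^0$. It follows that $\nu\leq2^{s-\theta_1}\leq2^{-\lambda}$.

The seed at $\Z^0$ is $2^{-\lambda}$-close to uniform. We may couple it with a uniform seed, independently of the sources, at an additional cost of $2\cdot2^{-\lambda}$. So the digest at $\Z^0$ is $2^{2-\lambda}$-uniform given all the other digests. The product of $\chi_\zeta$ over the $2^s$ digests therefore has expectation at most $2^{3-\lambda}=2^{-2^s\beta}$. Now apply Fact~\ref{fact:grid} with $M=2$.
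\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
We choose the parameters in the following order. First put
\[
s=wa,\qquad L=N^w,\qquad t=2^sL^2,\qquad g=2^s(m+2).
\]
Take $\nmExt$ from Lemma~\ref{lem:nme}, with $2wn$-bit inputs and with $\lambda,\sigma,r$ as in \eqref{eq:setup}. Next put
\[
\ell=\sigma+r,\qquad M=2L\ell,\qquad p=M^s,\qquad\beta=p(L\ell+g).
\]
Take $\Dig$ and $\theta_1$ from Lemma~\ref{lem:digest}. Finally, let $\theta=\max(\theta_0+s,\theta_1)$, with $\theta_0$ as in Section~\ref{sec:product}. All of these quantities are at most $\poly(N,m,\log n)$.

We view a digest as a pair $(u,\rho)\in\zo^\sigma\times\zo^r$. Define
\[
G_{T,T'}(x,(u,\rho))=\big(\rho\cdot\nmExt(x,(T,T'),u)\big)_{\leq m},\qquad
f(x)=\bigoplus_{T,T'\in[N]^w}G_{T,T'}\big(x_T,\Dig(x_{T'})\big).
\]
This function is explicit and $(w,\ell)$-simple.

Now fix a $(w,a,\theta)$-regular source, a string $\xi\neq0$, and a cylinder product $\psi=\prod_v\psi_v$. Split the $2w$ live blocks into two $w$-tuples $T_1$ and $T_2$. The \emph{support} of a tuple is the union of the supports of its blocks. The supports $V_1$ and $V_2$ of our two tuples have size $s$ and partition $V$. Let $\mathcal T_i$ be the set of tuples whose support is exactly $V_i$. Every tuple has support of size at most $s$, so
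\begin{equation}\label{eq:miss}
\text{every tuple outside $\mathcal T_i$ misses some variable of $V_i$.}
\end{equation}
Write $z$ for the variables in $V_1$ and $y$ for those in $V_2$. Write $X(z,y)$ for the source and $X_T(z,y)$ for the blocks in a tuple $T$. We drop an argument when the tuple does not depend on it. We must bound
\[
\Lambda=\big|\E_{z,y}[\chi_\xi(f(X(z,y)))\psi(z,y)]\big|.
\]

\paragraph{Phase I: Passing to a grid.}
Let $\Y=(\Y^j)_{j\in[M]^s}$ be a random grid for the variables in $V_2$. By Jensen's inequality in $z$ and Fact~\ref{fact:grid} in $y$,
\begin{equation}\label{eq:grid}
\Lambda^p\leq\E_{\Y}\E_z\prod_{j\in[M]^s}\Big(\chi_\xi(f(X(z,\Y^j)))\prod_{v\in V_1}\psi_v(z,\Y^j)\Big).
\end{equation}

\paragraph{Phase II: Fixing the harmful digests.}
Consider the digests $\Dig(X_{T'}(z,\Y^j))$. Let $\D$ be the array of those with $T'\in\mathcal T_2$. It is a function of $\Y$ alone.

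For each $T'\notin\mathcal T_2$, \eqref{eq:miss} shows that the digest does not depend on some fixed coordinate of $j$. Hence the array of all digests with $T'\notin\mathcal T_2$ always lies in a fixed set $\Omega$ of size
\[
|\Omega|\leq2^{L\ell M^{s-1}}\leq2^p.
\]
For $\tau\in\Omega$, let $I_\tau(\Y)$ be the inner expectation in \eqref{eq:grid}, with the indicator that this array equals $\tau$ inserted as an extra factor. Then
\begin{equation}\label{eq:sum}
\Lambda^p\leq\sum_{\tau\in\Omega}\E|I_\tau(\Y)|.
\end{equation}
Fix $\tau$. Let $D_{j,T'}$ denote the entry of $\D$ if $T'\in\mathcal T_2$, and the entry of $\tau$ otherwise. Inside $I_\tau$, we replace the digest in every call by the corresponding $D_{j,T'}$.

\paragraph{Phase III: Separating the two halves.}
Fix $\Y$, and view the integrand of $I_\tau$ as a function of $z$. By \eqref{eq:miss}, only two kinds of factors can depend on all the variables of $V_1$:
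\begin{itemize}
\item the indicators for digests with $T'\in\mathcal T_1$, whose product $\phi_\tau(z)$ does not depend on $\Y$;
\item the calls with $T\in\mathcal T_1$, which depend on $\Y$ only through $\D$.
\end{itemize}
All other factors form a cylinder product in $z$. Take two independent copies of each variable in $V_1$, giving points $\Z^\omega$ for $\omega\in\zo^s$. Fact~\ref{fact:grid} with side length $2$ yields $|I_\tau(\Y)|^{2^s}\leq Q_\tau(\D)$, where
\[
Q_\tau(\D)=\Big|\E_{\Z}\prod_{\omega}\Big(\phi_\tau(\Z^\omega)\prod_j\prod_{T\in\mathcal T_1}\prod_{T'}\chi_\xi\big(G_{T,T'}(X_T(\Z^\omega),D_{j,T'})\big)\Big)\Big|.
\]
This formula defines a number in $[0,1]$ for every possible array $\D$.

\paragraph{Phase IV: Making the good digests uniform.}
Let $\D_j$ be the part of $\D$ at grid point $j$. Call a character of $\D$ \emph{isolating} if, for some $j$, its factor on $\D_j$ is a nontrivial character of $D_{j,T_2}$ alone.

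Every isolating character has expectation at most $2^{-\beta}$ in absolute value. Indeed, fix all samples except the $s$ coordinates of $\Y^j$. Each $\D_{j'}$ with $j'\neq j$ misses one of these coordinates. So the other factors form a cylinder product, and Lemma~\ref{lem:digest} applies.

Let $P$ be the density of $\D$ with respect to the uniform distribution. Let $P_0$ be the sum of the isolating terms in its Fourier expansion. There are at most $2^{pL\ell}$ characters, so $|P_0|\leq\delta:=2^{-pg}$ everywhere. Thus $(P-P_0+\delta)/(1+\delta)$ is the density of some array $\D'$, and $\D'\approx_{2\delta}\D$. All isolating characters of $\D'$ have expectation zero. Equivalently, its entry at $(j,T_2)$ is exactly uniform given all entries at the other grid points.

\paragraph{Phase V: Applying the direct product theorem.}
We bound $\E[Q_\tau(\D')]$ by Corollary~\ref{cor:xor}. The $p$ runs are the grid points. The calls in each run are indexed by the triples $(\omega,T,T')$ with $T\in\mathcal T_1$. Such a call has source $X_T(\Z^\omega)$ and label $(T,T')$, and in run $j$ its seed is the first part of $D_{j,T'}$. Call number $0$ is $(0,T_1,T_2)$. There are at most $t$ other calls, and we repeat one of them if necessary.

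We check the hypotheses.
\begin{itemize}
\item The sources are independent of $\D'$, and $X_{T_1}(\Z^0)$ has min-entropy at least $\theta\geq\theta_0$.
\item The only other calls with label $(T_1,T_2)$ have source $X_{T_1}(\Z^\omega)$ for some $\omega\neq0$. By liveness, as in Lemma~\ref{lem:digest}, one of these equals $X_{T_1}(\Z^0)$ with probability at most $2^{s-\theta}\leq2^{-\theta_0}$.
\item By Phase IV, the seed of call $0$ in each run is uniform given all seeds of the other runs.
\item The bilinear form $(\rho,o)\mapsto\langle\xi,(\rho\cdot o)_{\leq m}\rangle$ is nondegenerate. So it equals $\langle\Theta\rho,o\rangle$ for an invertible linear map $\Theta$. Apply $\Theta$ to the second part of each $D_{j,T_2}$, and let $\R$ be the concatenation of the results. By Phase IV, $\R$ is uniform.
\end{itemize}
In $Q_\tau$, the calls numbered $0$ contribute $(-1)^{\langle\R,\A\rangle}$. The other calls contribute a sign determined by $(\D',\B)$. The factor $\prod_\omega\phi_\tau(\Z^\omega)$ is a function of the sources. Corollary~\ref{cor:xor} therefore gives
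\[
\E[Q_\tau(\D)]\leq\E[Q_\tau(\D')]+2\delta\leq2^{2-pg}.
\]
By \eqref{eq:sum} and Jensen's inequality,
\[
\Lambda^p\leq2^p\cdot2^{(2-pg)/2^s}\leq2^{p+1-p(m+2)}\leq2^{-pm}.
\]
Hence $\Lambda\leq2^{-m}$.
\end{proof}

\section{Putting everything together}\label{sec:together}

We first combine the reduction with the construction for regular sources.

\begin{proof}[Proof of Theorem~\ref{thm:network}]
We may assume $k\leq Nn$, since otherwise there are no such sources. Pad each block to length $n'=\max(n,k)\geq N$.

For $a=d,d-1,\dots,1$ in turn, define $m_a$ by equality in \eqref{eq:params}. Then take $f_a,\ell_a,\theta_a$ from Lemma~\ref{lem:core}, with $w=w_a$ and output length $m_a$. Increasing $\theta_a$ preserves hardness, so we may assume that it is an integer and is at least $d+2$. Each of these $d$ steps increases the parameters polynomially. Hence there is a constant $C_0=C_0(d)$ with
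\[
3m+1+2N\sum_{a=1}^d\theta_a\leq(Nm\log n')^{C_0}.
\]
Put $\gamma=1/(3C_0)$. Choose $C\geq1/\gamma$ so large that $2\log k\leq k^\gamma$ for all $k\geq2^C$. Then
\[
Nm\log n'\leq(N\log n)\cdot2k^\gamma\cdot\log k\leq k^{3\gamma}.
\]
So \eqref{eq:params} holds, and $\theta_a\leq k-1\leq n'-1$ for all $a$. Lemma~\ref{lem:reduction} now gives the theorem. The extractor makes $N^{O(d)}$ calls, each of which takes polynomial time.
\end{proof}

The results for adversarial sources follow.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the good sources as the hidden variables. A function of fewer than $8d^3$ of them is independent of some good source. That source is a block of $\X$, so the function guesses $\X$ with probability at most $2^{-k}$. Thus $\X$ is a $(d,8d^3,k)$-network source, and Theorem~\ref{thm:network} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
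Let $c=\lceil1/\delta\rceil$ and $K'=8c^3$. We use the extractor of Theorem~\ref{thm:main} for locality $c$, and increase $C$ so that $C\geq K'$.

Choose $K'$ of the good sources uniformly at random. The probability that some bad source depends on more than $c$ of the chosen ones is at most
\[
N\binom{K'}{c+1}\Big(\frac dK\Big)^{c+1}\leq N\cdot N^{-\delta(c+1)}<1.
\]
Take a choice for which this does not happen. Every fixing of the other good sources leaves an $(N,K',n,k)$-adversarial source of locality $c$. The extractor has error $2^{-m}$ on each of these sources, and hence on their mixture.
\end{proof}

\end{document}
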